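# Strictly outer actions of locally compact groups: a general criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an action of a locally compact group $G$ on a factor $M$ satisfies $M'\cap(M\rtimes G)=\mathbb C$ if and only if all twisted crossed products of $M$ by compact or abelian closed subgroups of $G$ are factors. No assumption is made on $G$ or $M$. For an outer action of a Lie group, the relative commutant is supported on a subgroup with solvable identity component, and it suffices to test connected abelian normal subgroups.

## 1. Introduction and results

A continuous action $\alpha:G\curvearrowright M$ of a locally compact group on a factor is *outer* if no $\alpha_g$ with $g\neq1$ is inner. It is *strictly outer* if $M'\cap(M\rtimes G)=\mathbb C$ [Va05]. For discrete groups, Fourier series show that the two conditions agree. In general the second is stronger and much harder to check. This paper answers the following problem, posed by Morando [Mo, Problem 1].

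**Problem 1.** *Characterize the strictly outer actions of locally compact groups on factors.*

The known answers restrict either the factor or the group.

- Marrakchi and Vaes [MV] proved that outer actions on full factors are strictly outer. Morando [Mo] obtained strict outerness on any $\sigma$-finite factor when every $\alpha_g$, $g\ne1$, has spectral gap. Neither result applies to the hyperfinite $\mathrm{II}_1$ factor.
- For compact groups, strict outerness is equivalent to minimality [Va01, Proposition 6.2]. If $G$ has a compact open subgroup $K$, Nishihara [Ni] showed that it is equivalent to outerness together with minimality of $\alpha|_K$.
- For $G=\mathbb R$, trace scaling flows are strictly outer by the Connes–Takesaki relative commutant theorem [CT]. Houdayer and Marrakchi [HM, Corollary E] proved that an outer flow preserving a semifinite trace is strictly outer if its crossed product is a factor. They use a resonance theorem for abelian groups [HM, Theorem D].

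The crossed product of a strictly outer action is a factor. It remains one after restricting to a closed subgroup and twisting by a scalar $2$-cocycle. Our main result is the converse.

**Theorem A.** *Let $\alpha:G\curvearrowright M$ be an action of a locally compact group on a factor. The following are equivalent.*

1. *$\alpha$ is strictly outer.*
2. *The twisted crossed product $M\rtimes_\omega H$ is a factor for every closed subgroup $H<G$ and every continuous $2$-cocycle $\omega:H\times H\to\mathbb T$.*
3. *The same holds whenever $H$ is compact or abelian.*
4. *The restrictions of $\alpha$ to all compact subgroups and all closed abelian subgroups are strictly outer.*

Examples 3.7 and 3.8 show that neither the cocycles nor the compact subgroups can be omitted.

For Lie groups, far fewer subgroups are needed. Let $N(G)$ be the smallest closed subgroup such that $M'\cap(M\rtimes G)\subset M\rtimes N(G)$. It is normal in $G$.

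**Theorem B.** *Let $\alpha:G\curvearrowright M$ be an outer action of a Lie group, not necessarily connected, on a factor. Then the identity component of $N(G)$ is solvable. Moreover, $\alpha$ is strictly outer if and only if $M\rtimes_\omega H$ is a factor for every closed connected abelian normal subgroup $H$ and every $G$-invariant continuous alternating bicharacter $\omega$ on $H$.*

The crossed product of a factor by an abelian group is a factor exactly when the Connes spectrum is full [CT]. For many groups, Theorem B thus reduces Problem 1 to one Connes spectrum.

**Corollary C.** *Let $V$ be a finite dimensional real vector space. Let $L<\mathrm{GL}(V)$ be a closed subgroup that acts irreducibly and preserves no nonzero alternating form. An action of $V\rtimes L$ on a factor is strictly outer if and only if it is outer and its restriction to $V$ has full Connes spectrum.*

This covers the $ax+b$ group, the affine groups, the groups $\mathbb R^n\rtimes\mathrm O(n)$ and the Poincaré group. For $V=\mathbb R$ and $L=1$, it is the theorem of Houdayer and Marrakchi without the invariant trace.

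The main step towards these results is the following.

**Theorem D.** *Let $G$ be a connected Lie group whose Lie algebra satisfies $\mathfrak g=[\mathfrak g,\mathfrak g]$. If $\alpha:G\curvearrowright M$ is an action on a factor with $N(G)=G$, then every $\alpha_g$ is inner.*

The proof is microlocal. An element of the relative commutant has a support in $G$ and a frequency for the conjugation action of $G$. A commutation relation links the two. If we move an element of small support past elements supported near $g_1,\dots,g_m$, we find that it is almost invariant under each $g_i$. The Solovay–Kitaev theorem extends this to all group elements near the identity, which excludes high frequencies. Two commutator steps remove the assumption of small support. It follows that some nonzero element of the relative commutant has honest Fourier coefficients, and these implement $\alpha$.

## 2. Preliminaries

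Throughout, $M$ is a factor, actions are continuous and subgroups are closed.

**Crossed products.** We refer to [Ta, Chapter X]. The algebra $M\rtimes G$ acts on $\mathcal H=L^2(G,L^2M)$ by
$$(x\xi)(s)=\alpha_{s^{-1}}(x)\xi(s),\qquad (u_g\xi)(s)=\xi(g^{-1}s).$$
Its commutant is generated by operators commuting with $L^\infty(G)$ and by unitaries normalizing $L^\infty(G)$. Given a $2$-cocycle $\omega$, the algebra $M\rtimes_\omega G$ is generated by $M$ and the unitaries
$$(u^\omega_g\xi)(s)=\omega(g,g^{-1}s)\,\xi(g^{-1}s).$$
When $M=\mathbb C$ we write $\lambda_g$ and $\lambda_g^\omega$. For a subgroup $H<G$ we put
$$\mathcal C_H=M'\cap(M\rtimes H)\subset\mathcal C_G.$$
We write $\beta_g=\operatorname{Ad}u_g$, and $\beta_\phi=\int\phi(g)\beta_g\,dg$ for $\phi\in L^1(G)$. These maps preserve $\mathcal C_G$.

**Multipliers and supports.** We refer to [Ey] and [BB, Sections 2 and 3]. Each $f$ in the Fourier–Stieltjes algebra $\mathrm B(G)$ defines a normal $M$-bimodular map $a\mapsto f\cdot a$ on $M\rtimes G$. It has norm at most $\|f\|$ and satisfies $f\cdot(xu_g)=f(g)xu_g$. For $f$ in the Fourier algebra $\mathrm A(G)$, the element $f\cdot a$ is a slice of $W(a\otimes1)W^*$, where $W=(s\mapsto\lambda_s)$. For a character $\chi$, we have $\chi\cdot a=\chi a\chi^*$.

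The *support* of $a$ is the set of $g\in G$ such that $f\cdot a\neq0$ whenever $f\in\mathrm A(G)$ and $f(g)\ne0$. We use the following facts.

- The support is empty only if $a=0$. Moreover, $\operatorname{supp}(f\cdot a)\subset\operatorname{supp}f\cap\operatorname{supp}a$, $\operatorname{supp}a^*=(\operatorname{supp}a)^{-1}$ and $\operatorname{supp}(ab)\subset\overline{\operatorname{supp}a\,\operatorname{supp}b}$.
- A point $g$ lies in $\operatorname{supp}a$ if and only if $1_{gV}a1_V\neq0$ for all nonempty open sets $V$.
- An element lies in $M\rtimes H$ if and only if it is supported in $H$, if and only if it commutes with $L^\infty(H\backslash G)$. Its supports computed in $H$ and in $G$ then agree.

We define $N(H)$ as the closure of the union of the supports of the elements of $\mathcal C_H$. By the next lemma, this agrees with the definition in the introduction. If $H$ is normal in $G$, so is $N(H)$, because $\beta$ preserves $\mathcal C_H$.

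**Lemma 2.1.**

1. *If $a,b\in\mathcal C_G$ are nonzero, then $(f\cdot a)b\neq0$ for some $f\in\mathrm A(G)$.*
2. *$N(G)$ is a normal subgroup and $\mathcal C_G=\mathcal C_{N(G)}$.*
3. *If $H\cap N(G)$ is open in $N(G)$, then $N(H)=H\cap N(G)$.*
4. *If $\alpha$ is outer but not strictly outer, then $N(G)$ is not discrete.*

*Proof.* (1) The projection onto the closed span of $L^\infty(G)b\mathcal H$ commutes with $(M\rtimes G)'$, with $L^\infty(G)$ and with $M$. It therefore lies in the center of $M$, and equals $1$. If all $(f\cdot a)b$ vanish, then $(a\otimes1)W^*(b\otimes1)=0$. Slicing gives $aL^\infty(G)b=0$, so $a=0$.

(2) Using multipliers, we see that $g\in N(G)$ if and only if every neighborhood of $g$ contains the support of a nonzero element of $\mathcal C_G$. By (1), $N(G)$ is closed under products. It is clearly closed under inversion and conjugation. The same description gives (3). Statement (4) follows from (2) and the discrete case. ∎

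**Intertwiners.** As in [MV] and [Mo], consider the algebra of $M$-bimodule endomorphisms of $\mathcal H$,
$$\mathcal N_G=M'\cap\big(M\mathbin{\overline\otimes}\mathbb B(L^2G)\big).$$
The action $\alpha\otimes\operatorname{Ad}\rho$, where $\rho$ is the right regular representation, preserves $\mathcal N_G$. It has fixed points $\mathcal C_G$ and restricts to translation on $L^\infty(G)$. Landstad's characterization of dual actions [NT, Chapter II, §2] says that an algebra with an equivariant unital copy of $L^\infty(G)$ is generated by that copy and the fixed points. Hence
$$\mathcal N_G=\mathcal C_G\vee L^\infty(G).\tag{2.1}$$

**Lemma 2.2.**

1. *If $\alpha|_H$ is strictly outer, then $M\rtimes_\omega H$ is a factor for every $\omega$.*
2. *Let $G$ be a connected Lie group with $N(G)=G$, and let its universal cover $\widetilde G$ act through $G$. Then $N(\widetilde G)=\widetilde G$.*

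*Proof.* (1) By (2.1), the center lies in $\mathcal N_H=L^\infty(H)$. It commutes with the $u_g^\omega$, so it consists of constants.

(2) By (2.1), $L^\infty(\widetilde G/N(\widetilde G))$ is central in $\mathcal N_{\widetilde G}$. So if $\tilde g\notin N(\widetilde G)$ and $V$ is a small neighborhood of $1$, there is no nonzero bimodule map $L^2(V,L^2M)\to L^2(\tilde gV,L^2M)$. For small $V$, the covering map identifies these bimodules with the corresponding ones for $G$. Thus the image of $\tilde g$ lies in the support of no element of $\mathcal C_G$. Since these supports have dense union, $N(\widetilde G)$ is dense. ∎

**The commutation relation.** An *expansion* of a function $\Phi:G\to\mathcal C_G$ on a set $U$ is an identity $\Phi(g)=\sum_jf_j(g)b_j$ for $g\in U$, where $f_j\in\mathrm A(G)$, $b_j\in\mathcal C_G$ and $\sum_j\|f_j\|\|b_j\|<\infty$. The next lemma is a form of the braided commutativity of Yetter–Drinfeld algebras (compare [ET]).

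**Lemma 2.3.** *Let $a,b\in\mathcal C_G$, with $\operatorname{supp}a$ compact.*

1. *If $\beta_g(b)=\sum_j f_j(g)b_j$ is an expansion near $\operatorname{supp}a$, then $ab=\sum_jb_j(f_j\cdot a)$.*
2. *If $\beta_g^{-1}(b)=\sum_j f_j(g)b_j$ is an expansion near $\operatorname{supp}a$, then $ba=\sum_j(f_j\cdot a)b_j$.*

*Proof.* Choose $\vartheta\in\mathrm A(G)$ equal to $1$ near $\operatorname{supp}a$ and supported where the expansion holds. The normal maps $z\mapsto(\vartheta\cdot z)b$ and $z\mapsto\sum_jb_j(\vartheta f_j\cdot z)$ agree on $xu_g$, because $xu_gb=\beta_g(b)xu_g$. So they agree on $a$. The proof of (2) is symmetric. ∎

Taking $b=0$ shows that, for any $\Phi$ with an expansion near $\operatorname{supp}a$, the element
$$\int\Phi\,da=\sum_jb_j(f_j\cdot a)$$
depends only on the germ of $\Phi$ along $\operatorname{supp}a$.

Call $b$ *regular* if $b=\beta_\phi(b_0)$, where $b_0\in\mathcal C_G$ and $\phi\in\mathrm A(G)$ both have compact support. Let $\vartheta\in\mathrm A(G)$ have compact support. The map $t\mapsto\big(s\mapsto\vartheta(s)\phi(s^{-1}t)\big)$ belongs to $L^1(G,\mathrm A(G))=L^1(G)\mathbin{\widehat\otimes}\mathrm A(G)$. Hence, for $s$ in any given compact set,
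$$\phi(s^{-1}t)=\sum_jf_j(s)\phi_j(t),\qquad\beta_s(b)=\sum_jf_j(s)\beta_{\phi_j}(b_0),\tag{2.2}$$
with $\sum_j\|f_j\|\|\phi_j\|_1<\infty$. Replacing $s$ by $s^{-1}$ gives expansions of $\beta_s^{-1}(b)$.

**Approximation by words.** Let $G$ be a connected Lie group of dimension $d\geq1$ with perfect Lie algebra. Fix a right invariant Riemannian metric. Write $|g|$ for the distance from $g$ to $1$, and $B(g,r)$ for closed balls.

The next lemma is the Solovay–Kitaev theorem; see [DN], and [Ku] for perfect groups. We recall its proof because we also need to control the terminal segments $s_l\cdots s_1$ of a word $s_L\cdots s_1$.

**Lemma 2.4.** *There are nonempty relatively compact open sets $V_1,\dots,V_m\subset G$ and a constant $c$ with the following property. For all $g_i\in V_i$, $k\in B(1,1)$ and $0<\varepsilon<1/e$, there is a word $w$ in the $g_i^{\pm1}$ such that $|kw^{-1}|\le\varepsilon$, the length of $w$ is at most $c|\log\varepsilon|^c$, and all terminal segments of $w$ lie in $B(1,c)$.*

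*Proof.* Fix a small $\varepsilon_0$. Choose the $V_i$ so that every choice of $g_i\in V_i$ is $\varepsilon_0$-dense in $B(1,1)$. Suppose that every $k\in B(1,1)$ is within $\varepsilon_j$ of a word $w_j(k)$ of length at most $(4d+1)^j$ whose terminal segments lie in $B(1,|k|+b_j)$. This holds for $j=0$ with $b_0=\varepsilon_0$.

Write $k=\exp(Z)w_j(k)$. Since $\mathfrak g$ has a basis of brackets, $Z=\sum_{i=1}^d[P_i,Q_i]$ with $|P_i|,|Q_i|=O(\varepsilon_j^{1/2})$. Put
$$w_{j+1}(k)=\prod_{i=1}^d\big[w_j(\exp P_i),\,w_j(\exp Q_i)\big]\cdot w_j(k).$$
By the Baker–Campbell–Hausdorff formula, this word is within $\varepsilon_{j+1}=c_0\varepsilon_j^{3/2}$ of $k$. A terminal segment of $v^{-1}$ is a terminal segment of $v$ multiplied by $v^{-1}$. So we may take $b_{j+1}=b_j+O(\varepsilon_j^{1/2})$. If $\varepsilon_0$ is small, $\varepsilon_j$ decreases doubly exponentially and $b_j$ stays bounded. ∎

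In particular, any such $g_1,\dots,g_m$ generate a dense subgroup. As $\mathfrak g$ is perfect, they fix no nonzero vector of $\mathfrak g^*$.

## 3. Proof of the theorems

Until the end of the proof of Theorem D, we assume that $G$ is a nontrivial connected Lie group with perfect Lie algebra and that $N(G)=G$. We write $\mathcal C=\mathcal C_G$.

**Smooth elements.** Call $b\in\mathcal C$ *smooth* if $g\mapsto\beta_g(b)$ is smooth in norm. Let $D_Y$ be the derivation generating $\beta_{\exp(tY)}$. Fix an orthonormal basis $(Y_j)$ of $\mathfrak g$. Put $D_j=D_{Y_j}$, and $D_I=D_{j_1}\cdots D_{j_r}$ for a word $I=(j_1,\dots,j_r)$. For a test function $f$,
$$D_Y(f\cdot a)=f\cdot D_Ya+(\widetilde Yf)\cdot a,\tag{3.1}$$
where $\widetilde Y$ is the vector field equal to $\operatorname{Ad}_gY-Y$ at $g$, in the right trivialization.

Test functions belong to $\mathrm A(G)$ [Ey, 3.26]. Using Fourier series in charts, we find an integer $\ell$ with the following two properties for functions supported in a fixed compact set. First, $\|f\|_{\mathrm A(G)}\le c\|f\|_{C^\ell}$. Second, a smooth $\Phi:G\to\mathcal C$ has an expansion of total norm at most $c\|\Phi\|_{C^\ell}$.

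For smooth $b$, Lemma 2.3 gives $ab=\int\beta_g(b)\,da(g)$. This has two consequences. If $a$ is supported in a fixed compact set with compact neighborhood $K$, then for $y\in\mathcal C$,
$$\|yab\|\le c\|a\|\max_{|I|\le\ell}\sup_{g\in K}\|y\beta_g(D_Ib)\|.\tag{3.2}$$
Next, suppose that $\operatorname{supp}a\subset B(g_0,\sigma)$ with $g_0$ bounded and $\sigma$ small. Suppose that $\|D_Ib\|=O(\mu^{|I|})$, where $1\le\mu\le1/\sigma$. Let $t_j$ be the coordinates of $\log(gg_0^{-1})$ and put $t_I=t_{j_1}\cdots t_{j_r}$. Taylor's formula gives, for every $r$,
$$ab=\sum_{|I|<r}\frac1{|I|!}\,D_I\beta_{g_0}(b)\,(t_I\cdot a)+O\big((\sigma\mu)^r\sigma^{-\ell}\|a\|\big).\tag{3.3}$$

**An ideal of sequences.** Take $V_1,\dots,V_m$ as in Lemma 2.4. Let $\mathcal E$ be the span of the products $e_1\cdots e_m$, where $e_i\in\mathcal C$ is smooth with compact support in $V_i$. This space is stable under the $D_j$. Since $N(G)=G$, each $V_i$ carries a nonzero smooth element. Applying Lemma 2.1(1) repeatedly, we see that $\mathcal E$ contains a nonzero product.

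Fix a sequence $h=h_n\to0$ of positive numbers. Objects may now depend on $n$, and the constants in $O(\cdot)$ and $\asymp$ do not. A sequence is *negligible* if it is $O(h^\nu)$ for all $\nu$. An estimate valid for every sequence of parameters holds uniformly in the parameters, as one sees by testing it on near maximizers. We use this whenever we sum or integrate.

A *bump of size $\sigma$* is a function supported in a ball of radius $O(\sigma)$ whose derivatives of order $j$ are $O(\sigma^{-j})$. Its norm in $\mathrm A(G)$ is $O(\sigma^{-\ell})$. A compact set has a partition of unity made of $O(\sigma^{-d})$ such bumps, centered in that set.

Let $\mathcal A$ be the $*$-algebra of sequences $y$ in $\mathcal C$ that are supported in a fixed compact set and satisfy $\|y\|=O(h^{-c})$ for some $c$. For $y\in\mathcal A$, let $v(y)$ be the supremum of the $\nu$ such that
$$\|y\beta_g(e)\|=O(h^\nu)\quad\text{for all }e\in\mathcal E\text{ and all bounded sequences }g\text{ in }G.$$
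Put $\mathcal I=\{y\in\mathcal A:v(y)=\infty\}$. We have $v(\beta_gy)=v(y)$ for bounded $g$. If $z\in\mathcal A$ and $\|z\|=O(h^{-c})$, then $v(zy)\ge v(y)-c$. By (3.2), also $v(yz)\geq v(y)-c$. Thus $\mathcal I$ is a two-sided ideal. The $C^*$-identity shows that $y^*y\in\mathcal I$ implies $y\in\mathcal I$.

We first prove almost invariance for elements whose support is small compared with their inverse frequency.

**Lemma 3.1.** *Let $x\in\mathcal A$ be supported in $B(1,O(h^6))$. Suppose that $\|D_Ix\|=O(h^{-c-5|I|})$ for some $c$ and all $I$. If $|k|=O(h)$, then there is $c'$ such that*
$$v\big((1-\beta_k)^Jx\big)\ge J/4-c'\qquad\text{for all }J\ge0.$$

*Proof.* The hypotheses are stable under bounded conjugation, with the same $c$. So it suffices to estimate $(1-\beta_k)^J(x)\,e_1\cdots e_m$.

Put $\varepsilon=h^{11/2}$ and cut each $e_i$ with bumps of size $\varepsilon$. This gives $O(\varepsilon^{-dm})$ terms, and it suffices to treat the largest. We may therefore assume that $e_i$ is supported in $B(g_i,O(\varepsilon))$, with $g_i\in V_i$. Let $t_j$ and $t^i_j$ be the coordinates of $\log g$ and $\log(gg_i^{-1})$. Define two classes of sequences of smooth elements.

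- $\mathcal X_0$ consists of the sequences supported in $B(1,O(h^6))$ whose image under every word in the operators $h^5D_j$ and $h^{-6}t_j\cdot{}$ is bounded.
- $\mathcal E_i$ is defined in the same way, using $B(g_i,O(\varepsilon))$ and the operators $\varepsilon D_j$ and $\varepsilon^{-1}t_j^i\cdot{}$.

By (3.1) and the estimate for bumps, $h^{c_1}x\in\mathcal X_0$ and $h^{c_1}e_i\in\mathcal E_i$, where $c_1$ depends only on $c$ and $G$.

Let $\mathcal X_{J+1}$ be spanned, over bounded scalar sequences, by $h\mathcal X_J$ and the spaces $(1-\beta_k)\mathcal X_J$ with $|k|=O(h)$. By induction, $\mathcal X_J\subset\mathcal X_0$ is stable under $h^5D_j$, under $h^{-6}t_j\cdot{}$ and under $\beta_w$ for bounded $w$. Indeed, $\beta_w(1-\beta_k)=(1-\beta_{wkw^{-1}})\beta_w$. Moreover, conjugation by $\beta_k$ changes each of the other operators by a linear combination of operators of the same kind with coefficients $O(h)$.

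For $0\le l\le m$, put $P_l(x)=e_1\cdots e_l\,x\,e_{l+1}\cdots e_m$. It suffices to prove that
$$\|P_l(x)\|=O(h^{J/4})\qquad\text{for all }l,\ x\in\mathcal X_J,\ e_i\in\mathcal E_i.\tag{3.4}$$
This is clear for $J=0$. Assume it for $J$, and let $x\in\mathcal X_J$.

Apply (3.3), with $r$ large, to the products $xe_l$ and $e_lx$. The leading terms are $e_lx$ and $\beta_{g_l}(x)e_l$. A term with $|I|\geq1$ is a product of elements of $\mathcal X_J$ and $\mathcal E_l$, multiplied by $(h^6/\varepsilon)^{|I|}$ or by $(\varepsilon h^{-5})^{|I|}$. Both factors equal $h^{|I|/2}$. By the induction hypothesis,
$$P_{l-1}(x)-P_l(x)=O(h^{J/4+1/2}),\qquad P_l(x)-P_{l-1}(\beta_{g_l}x)=O(h^{J/4+1/2}).$$
Combining these estimates gives $P_l(\beta_{g_i}^{\pm1}x-x)=O(h^{J/4+1/2})$ for all $l$ and $i$. The same bound holds with $\beta_{w'}x$ in place of $x$, uniformly for $w'$ in a compact set.

Now let $|k|=O(h)$. By Lemma 2.4, $k=\exp(Z)w$, where $|Z|=O(\varepsilon)$ and $w$ is a word of length $O(|\log h|^{c_2})$ with bounded terminal segments. Telescoping along $w$ gives
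$$P_l(\beta_wx-x)=O\big(h^{J/4+1/2}|\log h|^{c_2}\big).$$
Taylor's formula for $\beta_{\exp Z}$ and the induction hypothesis give $P_l(\beta_kx-\beta_wx)=O(h^{J/4+1/2})$. Hence $P_l((1-\beta_k)x)=O(h^{(J+1)/4})$. This proves (3.4) for $J+1$. ∎

**Lemma 3.2.** *Let $y\in\mathcal A$ be smooth and supported in $B(g,O(h^6))$, with $D_jy\in\mathcal A$ for all $j$. Let $Y\in\mathfrak g$ satisfy $|Y|=O(h)$. Suppose that $\beta_s(y)y^*\in\mathcal I$ for every integer $j\geq1$ and every sequence $s=\exp(jY+O(h^5))$. Then $y\in\mathcal I$.*

*Proof.* Let $\psi\geq0$ be a bump of size $h^5$ equal to $1$ on $B(1,h^5)$. Then $x=\beta_\psi(y^*y)$ satisfies the hypotheses of Lemma 3.1. Put $k=\exp Y$. For $j\geq1$,
$$\beta_{k^j}(x)\,x=\iint\psi(r)\psi(r')\,\beta_{r'}\Big(\beta_s(y)^*\,\beta_s(y)y^*\,y\Big)\,dr\,dr',\qquad s=r'^{-1}k^jr.$$
This belongs to $\mathcal I$ by assumption. Therefore $x^2\equiv\big((1-\beta_k)^Jx\big)x$ modulo $\mathcal I$, for every $J$. Lemma 3.1 gives $x^2\in\mathcal I$, so $x\in\mathcal I$.

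Let $e'=\beta_{g'}(e)$ with $e\in\mathcal E$ and $g'$ bounded. For every unit vector $\eta$,
$$\int\psi(r)\|\beta_r(y)e'\eta\|^2\,dr\le\|e'\|\,\|xe'\|,$$
and the right side is negligible. Near $1$, the map $r\mapsto\beta_r(y)$ has Lipschitz constant $O(h^{-c})$. Averaging over $B(1,h^\nu)$ with $\nu$ arbitrarily large shows that $ye'$ is negligible. ∎

**Wave packets.** Let $g$ be a bounded sequence in $G$ and $p$ a sequence in $\mathfrak g^*$. A smooth $y\in\mathcal A$ is a *$(\kappa,\nu)$-packet at $(g,p)$* if it is supported in $B(g,O(h^\kappa))$ and, for some $c$,
$$\big\|(D_{j_1}-\mathrm ip(Y_{j_1}))\cdots(D_{j_r}-\mathrm ip(Y_{j_r}))\,y\big\|=O(h^{-c-\nu r})$$
for all $r$ and all indices. In that case, for bounded $s$, the Leibniz rule shows that
$$\beta_s(y)y^*\text{ is a }(\kappa,\nu)\text{-packet at }\big(sgs^{-1}g^{-1},\ p\circ\operatorname{Ad}_s^{-1}-p\big).\tag{3.5}$$

**Lemma 3.3.** *Every $(6,6)$-packet at $(g,p)$ with $|p|\asymp h^{-12}$ belongs to $\mathcal I$.*

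*Proof.* Since $\mathfrak g$ is perfect, for every $p$ there is a unit vector $Y$ with $|p\circ\operatorname{ad}Y|\asymp|p|$. We treat four kinds of packets in turn.

*Step 1: $(7,4)$-packets $y$ at $(1,p)$ with $|p|\asymp h^{-5}$.* Choose $Y$ with $p(Y)=\pi$ and $|Y|=O(h^5)$, and put $k=\exp Y$. Then
$$1+\beta_k=-\int_0^1e^{-\mathrm i\pi t}\beta_{\exp(tY)}\,dt\ (D_Y-\mathrm i\pi),$$
so $\|(1+\beta_k)^Jy\|=O(h^{J-c})$. Lemma 3.1 gives $v((1-\beta_k)^Jy)\geq J/4-c'$. The polynomials $(1+z)^J$ and $(1-z)^J$ are coprime. Bézout's identity thus gives $v(y)\geq\min(J-c,\,J/4-c')$ for all $J$.

*Step 2: $(8,4)$-packets $y$ at $(g,p)$ with $|g|=O(h^4)$ and $|p|\asymp h^{-8}$.* Choose $Y$ with $|Y|=h^3$ and $|p\circ\operatorname{ad}Y|\asymp h^{-5}$. For $s=\exp(jY+O(h^5))$,
$$|sgs^{-1}g^{-1}|=O(h^7),\qquad p\circ\operatorname{Ad}_s^{-1}-p=-j\,p\circ\operatorname{ad}Y+O(h^{-3}).$$
By (3.5) and Step 1, $\beta_s(y)y^*\in\mathcal I$. Lemma 3.2 gives $y\in\mathcal I$.

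*Step 3: $(4,6)$-packets $y$ at $(1,p)$ with $|p|\asymp h^{-8}$.* We decompose $y$ into packets covered by Step 2. Fix a test function $\vartheta$ on $(-\pi,\pi)^d\subset\mathfrak g$ with $\vartheta(0)=1$. For $q\in h^{-4}\mathbb Z^d\subset\mathfrak g^*$, put
$$y_q=(2\pi)^{-d}\int\vartheta(Z)\,e^{-\mathrm ih^4q(Z)}\,\beta_{\exp(h^4Z)}(y)\,dZ.$$
Fourier inversion at $Z=0$ gives $y=\sum_qy_q$.

Differentiating $e^{-\mathrm ih^4p(Z)}\beta_{\exp(h^4Z)}(y)$ in a direction $Y$ inserts the operator
$$h^4D_{Y'}-\mathrm ih^4p(Y)=h^4\big(D_{Y'}-\mathrm ip(Y')\big)+O(1),\qquad Y'=Y+O(h^4).$$
So the derivatives of order $r$ of this function are $O(h^{-c-2r})$. Integration by parts gives $\|y_q\|=O\big(h^{-c}(h^6|q-p|)^{-r}\big)$ for every $r$. The sum over $|q-p|>h^{-7}$ is therefore negligible. The remaining $q$ are polynomially many and satisfy $|q|\asymp h^{-8}$.

Fix such a $q$. In exponential coordinates $X=h^4Z$, the operator $D_Y$ acts on $\beta_{\exp X}(y)$ as a vector field $\partial_Y+O(|X|)\partial$. On the domain of integration, $|X||q|=O(h^{-4})$. Integrating by parts, we see that $D_j-\mathrm iq(Y_j)$ replaces $\vartheta$ by $h^{-4}\vartheta_1$, where $\vartheta_1$ stays in a bounded set of test functions. By iteration, $y_q$ is a $(4,4)$-packet at $(1,q)$.

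Finally, cut $y_q$ with bumps $f$ of size $h^8$. The vector fields $\widetilde Y_j$ are $O(h^4)$ on $B(1,O(h^4))$, so $h^4\widetilde Y_jf$ is again a bump of size $h^8$. By (3.1), each $f\cdot y_q$ is an $(8,4)$-packet at $(g,q)$ with $|g|=O(h^4)$. Step 2 gives $y\in\mathcal I$.

*Step 4: the packets of the statement.* Choose $Y$ with $|Y|=h^4$ and $|p\circ\operatorname{ad}Y|\asymp h^{-8}$. For $s=\exp(jY+O(h^5))$,
$$|sgs^{-1}g^{-1}|=O(h^4),\qquad p\circ\operatorname{Ad}_s^{-1}-p=-j\,p\circ\operatorname{ad}Y+O(h^{-7}).$$
By (3.5), Step 3 applies to $\beta_s(y)y^*$. Lemma 3.2 concludes the proof. ∎

*Proof of Theorem D.* Fix a nonzero product $a=a_1\cdots a_m\in\mathcal E$. We first show that the distribution $f\mapsto(f\cdot a)a$ is a smooth function.

Let $\varphi$ be a bounded functional on $\mathcal C$. Define a distribution $S$ on $G^m$, with compact support in $V_1\times\dots\times V_m$, by
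$$S(f_1\otimes\dots\otimes f_m)=\varphi\big((f_1\cdot a_1)\cdots(f_m\cdot a_m)\,a\big).$$
Trivialize cotangent spaces by right translation. We claim that every point $(g_i,\xi_i)_{i}$ of the wave front set of $S$ satisfies
$$\xi_i\circ\operatorname{Ad}_{g_i}=\xi_i\quad\text{for all }i.\tag{3.6}$$

Suppose that (3.6) fails for $i=l$. Choose charts $\theta_i$ near $g_i$, cutoffs $\vartheta_i$ with small supports, and a narrow cone $\Gamma$ around $(\xi_i)_i$. We can arrange that, for $\zeta\in\Gamma$, the phase $\phi=\zeta_l\cdot\theta_l$ satisfies $\max_j|\widetilde Y_j\phi|\asymp|\zeta|$ on $\operatorname{supp}\vartheta_l$.

Let $\zeta\to\infty$ along any sequence in $\Gamma$, and put $h=|\zeta|^{-1/12}$. Let $f$ be a bump of size $h^6$ centered at $g'\in\operatorname{supp}\vartheta_l$, and put $p(Y)=\widetilde Y\phi(g')$. Then $|p|\asymp h^{-12}$, and
$$\big(\widetilde Y_j-\mathrm ip(Y_j)\big)(fe^{\mathrm i\phi})=h^{-6}f_1e^{\mathrm i\phi}$$
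for another bump $f_1$ of size $h^6$. By (3.1), $(f\vartheta_le^{\mathrm i\phi})\cdot a_l$ is a $(6,6)$-packet at $(g',p)$. Lemma 3.3 and a partition of unity give $(\vartheta_le^{\mathrm i\phi})\cdot a_l\in\mathcal I$. Since $\mathcal I$ is an ideal, $S\big(\bigotimes_i\vartheta_ie^{\mathrm i\zeta_i\cdot\theta_i}\big)$ is negligible. This proves the claim.

The push-forward of $S$ under the multiplication map $G^m\to G$ is $f\mapsto\varphi((f\cdot a)a)$. A covector $\xi$ can lie in its wave front set only if a pull-back of $\xi$ lies in the wave front set of $S$ [Hö, Theorem 8.2.12]. The pull-back at $(g_1,\dots,g_m)$ has components $\xi_i=\xi\circ\operatorname{Ad}_{g_1\cdots g_{i-1}}$. By (3.6), $\xi$ would be fixed by every $g_i$, which forces $\xi=0$. So the push-forward is smooth for every $\varphi$.

By uniform boundedness, the local Fourier transforms of $f\mapsto(f\cdot a)a$ decay rapidly in norm. Hence there is a continuous compactly supported function $F:G\to\mathcal C$ such that
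$$(f\cdot a)a=\int f(g)F(g)\,dg\qquad\text{for all }f\in\mathrm B(G).$$

We now use Haagerup's operator valued weight $T$ from $M\rtimes G$ to $M$ [Ha, Theorem 3.1]. It is normal and faithful, and $T(z)=\sup_\phi\phi\cdot z$ for $z\geq0$. Here $\phi$ ranges over the continuous positive definite functions such that the kernel $\phi(s^{-1}t)$ defines an operator at most $1$ on $L^2(G)$.

Writing $\phi(s^{-1}t)=\sum_j\overline{f_j(s)}f_j(t)$ gives $\phi\cdot(a^*a)=\sum_j(f_j\cdot a)^*(f_j\cdot a)$. So, for $\eta\in\mathcal H$,
$$\big\langle(\phi\cdot(a^*a))\,a\eta,a\eta\big\rangle=\iint\phi(s^{-1}t)\langle F(t)\eta,F(s)\eta\rangle\,ds\,dt\le\int\|F(t)\eta\|^2dt.$$
The element $T(a^*a)$ is invariant under the inner automorphisms of $M$, so it is a scalar $\tau\in(0,\infty]$. Choosing $\eta$ with $a\eta\neq0$ shows that $\tau<\infty$.

Thus $E(z)=\tau^{-1}T(a^*za)$ defines a normal conditional expectation of $M\rtimes G$ onto $M$. We have $E(u_g)x=\alpha_g(x)E(u_g)$ for $x\in M$, and $E(u_g)\to1$ weakly as $g\to1$. So $\alpha_g$ is inner for all $g$ near $1$. As $G$ is connected, every $\alpha_g$ is inner. ∎

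**Abelian quotients.** From now on, $G$ is an arbitrary locally compact group.

**Lemma 3.4.** *Let $L$ be a normal subgroup with $G/L$ abelian. Let $x_j,y_j\in\mathcal C_G$ satisfy $\sum_j\|x_j\|\|y_j\|<\infty$. Suppose that $\sum_j(\chi\cdot x_j)y_j=0$ for all characters $\chi$ of $G/L$. Then*
$$\sum_j(f\cdot x_j)y_j=0\qquad\text{for all }f\in\mathrm B(G/N(L)).$$
*If $\mathcal C_L=\mathbb C$, then moreover $\sum_jx_j\otimes y_j=0$.*

*Proof.* After rescaling, $x=(x_j)$ is a bounded row and $y=(y_j)$ is a bounded column. Let $q\in\mathcal C_G\mathbin{\overline\otimes}\mathbb B(\ell^2)$ be the supremum of the right supports of the rows $\chi\cdot x$. Then $xq=x$ and $qy=0$.

The entries of $q$ commute with all characters of $G/L$. So they lie in $\mathcal C_L\subset M\rtimes N(L)$. The multiplier $f$ is right modular over $M\rtimes N(L)$, and therefore $(f\cdot x)y=(f\cdot x)qy=0$. If $\mathcal C_L=\mathbb C$, the entries of $q$ are scalars, and $\sum_jx_j\otimes y_j=\sum_{i,j}q_{ij}\,x_i\otimes y_j=0$. ∎

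Let $a,b$ be regular. Choose expansions $\beta_s(b)=\sum_jf_j(s)b_j$ near $\operatorname{supp}a$ and $\beta_s^{-1}(a)=\sum_jf_j'(s)a_j$ near $\operatorname{supp}b$. Multiplication by a character $\chi$ commutes with $\beta$. The two parts of Lemma 2.3 therefore give
$$\sum_j(\chi\cdot b_j)(f_j\cdot a)=a\,(\chi\cdot b)=\sum_j(\chi f_j'\cdot b)\,a_j.\tag{3.7}$$

**Proposition 3.5.** *If $L$ is a normal subgroup with $G/L$ abelian, then $[N(G),N(G)]\subset N(L)$.*

*Proof.* Suppose that $g,k\in N(G)$ and $gkg^{-1}\notin kN(L)$. Choose open neighborhoods $U$ of $g$ and $V$ of $k$, and a function $f\in\mathrm A(G/N(L))$, such that $f=1$ on $V$ and $f=0$ on $UVU^{-1}$.

By Lemma 2.1(1), there are elements of $\mathcal C_G$ with compact supports in $U$ and $V$ whose product is nonzero. Applying $\beta_\phi$, with $\phi$ far enough in an approximate identity, gives regular elements $a,b$ with the same properties. By (3.7) and Lemma 3.4,
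$$\sum_j(f\cdot b_j)(f_j\cdot a)=\sum_j(ff_j'\cdot b)\,a_j.$$
The right side is $ab$, because $f\cdot b=b$. The left side is $\int f\cdot\beta_s(b)\,da(s)$. This vanishes, because $f\cdot\beta_s(b)=0$ for $s\in U$. We have reached a contradiction. ∎

**Abelian subgroups.** Identity (3.8) below is the polarized form of the resonance property of [HM, Theorem D]. Here it is obtained without a trace.

**Proposition 3.6.** *Let $Q$ be a normal subgroup of $G$ that is a connected abelian Lie group. Suppose that $\alpha|_Q$ is outer but not strictly outer. Then there are a connected subgroup $H<Q$, normal in $G$, and a $G$-invariant continuous alternating bicharacter $\omega$ on $H$, such that $M\rtimes_\omega H$ is not a factor.*

*Proof.* The group $Q\times\widehat Q$ acts on $\mathcal C_Q$ by $a\mapsto\chi\cdot\beta_t(a)$. This action is ergodic, since the fixed points of $\widehat Q$ lie in $M\cap M'$. Its Arveson spectrum $\Lambda\subset\widehat Q\times Q$ therefore equals its Connes spectrum, and is a closed subgroup [Ta, Chapter XI].

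Each $(q,s)\in\Lambda$ has approximate eigenvectors. These are nets of norm one elements $a_0$ such that, for all $\phi\in L^1(Q)$ and $f\in\mathrm A(Q)$,
$$\|\beta_\phi(a_0)-\hat\phi(q)a_0\|\to0,\qquad\|f\cdot a_0-f(s)a_0\|\to0,$$
where $\hat\phi(q)=\int\phi(t)q(t)\,dt$.

Let $(q,s),(q',s')\in\Lambda$, with approximate eigenvectors $a_0$ and $b_0$. Choose compactly supported $\phi,\vartheta\in\mathrm A(Q)$ with $\vartheta(s)=\vartheta(s')=1$ and $\hat\phi(q)\hat\phi(q')\neq0$. Put $a=\beta_\phi(\vartheta\cdot a_0)$ and $b=\beta_\phi(\vartheta\cdot b_0)$, and use the expansions (2.2), whose coefficient functions do not depend on $a_0$ and $b_0$. By (3.7) and Lemma 3.4, applied to $Q$ with $L$ trivial,
$$\sum_jb_j\otimes(f_j\cdot a)=\sum_j(f_j'\cdot b)\otimes a_j.$$
In the limit, the left side is $q'(s)\hat\phi(q)\hat\phi(q')\,b_0\otimes a_0$ and the right side is $\overline{q(s')}\hat\phi(q)\hat\phi(q')\,b_0\otimes a_0$. Hence
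$$q'(s)\,q(s')=1\qquad\text{for all }(q,s),(q',s')\in\Lambda.\tag{3.8}$$

If $\Lambda$ were discrete, $\mathcal C_Q$ would be spanned by eigenvectors. These have the form $xu_s$, so they are scalar by outerness. Thus the identity component $\Lambda^0$ of the Lie group $\Lambda$ is nontrivial. It is also open in $\Lambda$. Choose a nonzero $a\in\mathcal C_Q$ with spectrum in $\Lambda^0\setminus\{0\}$. Let $H$ be the closure of the projection of $\Lambda^0$ to $Q$. Then $a$ is a nonscalar element of $\mathcal C_H$.

Let $V$ be the quotient of $H$ by its maximal torus. The identity component of $\widehat H$ is $V^*$. The image of $\Lambda^0$ in $V^*\times V$ is a linear subspace that projects onto $V$. By (3.8) and connectedness, $\langle q',s\rangle+\langle q,s'\rangle=0$ on this subspace. So it is the graph of an alternating form $\Omega$. In other words, $q(t)=e^{\mathrm i\Omega(s,t)}$ for $(q,s)\in\Lambda^0$ and $t\in H$. It follows that
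$$e^{\mathrm i\Omega(t,\cdot)}\cdot\beta_t(a)=a\qquad\text{for all }t\in H.\tag{3.9}$$
Conjugation by $G$ preserves $\Lambda$. Hence it preserves $H$ and $\omega=e^{\mathrm i\Omega/2}$.

Let $W_\omega=(s\mapsto\lambda_s^{\bar\omega})$ and $\delta_\omega(z)=W_\omega(z\otimes1)W_\omega^*$ for $z\in M\rtimes H$. Then $\delta_\omega(xu_s)=xu_s^\omega\otimes\lambda_s^{\bar\omega}$. Checking on these elements gives
$$\operatorname{Ad}(u_t^\omega\otimes1)\,\delta_\omega(z)=\delta_\omega\big(e^{\mathrm i\Omega(t,\cdot)}\cdot\beta_t(z)\big).\tag{3.10}$$
By (3.9), the slices of $\delta_\omega(a)$ are central in $M\rtimes_\omega H$. If they were all scalar, $\delta_\omega(a)$ would commute with $L^\infty(H)\otimes1$. Then $a$ would commute with $L^\infty(H)$, and would be scalar. So $M\rtimes_\omega H$ is not a factor. ∎

*Proof of Theorem B.* Let $S$ be the identity component of $N(G)$. By Lemma 2.1(3), $N(S)=S$. By Lemma 2.2(2), $N(\widetilde S)=\widetilde S$.

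The derived series of $\widetilde S$ consists of closed simply connected subgroups. By Proposition 3.5 and induction, each term $P$ satisfies $N(P)=P$. The series stabilizes at a term with perfect Lie algebra, which acts by inner automorphisms by Theorem D. As $\alpha$ is outer, this connected group lies in the discrete kernel of $\widetilde S\to S$, and so is trivial. Hence $S$ is solvable.

Suppose that $\alpha$ is not strictly outer. Then $S\neq1$ by Lemma 2.1(4). Let $Q$ be the last nontrivial term of the closed derived series of $S$. It is connected, abelian and normal in $G$. By Proposition 3.5, $N(Q)=Q$. Proposition 3.6 now gives a twisted crossed product of the required form that is not a factor. The converse is Lemma 2.2(1). ∎

*Proof of Theorem A.* Lemma 2.2(1) gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is trivial. The other implications rest on the following claim.

*If $\alpha$ is not strictly outer, there are a subgroup $H$, a compact normal subgroup $K$ of $H$ with $H/K$ abelian, and a continuous $2$-cocycle $\omega$ on $H$ such that $M\rtimes_\omega H$ is not a factor.*

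Suppose first that $\alpha_g=\operatorname{Ad}w$ for some $g\neq1$. Then $w^*u_g$ is a nonscalar central element of $M\rtimes H$, where $H$ is the closed subgroup generated by $g$. Together with Theorem B, this proves the claim for Lie groups, with $K$ trivial. It also allows us to assume that $\alpha$ is outer.

By the Gleason–Yamabe theorem [MZ], $G$ has an open subgroup $G_1$ with arbitrarily small compact normal subgroups $K$ such that $G_1/K$ is a Lie group. By parts (3) and (4) of Lemma 2.1, $\mathcal C_{G_1}\neq\mathbb C$. Averaging a nonscalar element over a small enough $K$ gives a nonscalar $c\in\mathcal C_{G_1}$ that commutes with $M\rtimes K$. If $M\rtimes K$ is not a factor, take $H=K$.

Otherwise, consider the projection $e=\int_Ku_k\,dk$. Let $K<H<G_1$, and let $\omega$ be a normalized cocycle pulled back from $H/K$. Then $e$ commutes with every $u^\omega_g$, and $exe=\big(\int_K\alpha_k(x)\,dk\big)e$ for $x\in M$. Therefore
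$$e(M\rtimes_\omega H)e\cong M^K\rtimes_\omega(H/K).\tag{3.11}$$
In particular, $M^K$ is a factor. Since $M\rtimes K$ is a factor, multiplication by $e$ is injective on its commutant. Thus $ce$ is a nonscalar element of $(M^K)'\cap(M^K\rtimes G_1/K)$.

The Lie case now gives an abelian subgroup $H/K$ and a cocycle $\omega$ for which the right side of (3.11) is not a factor. Then $M\rtimes_\omega H$ is not a factor either. This proves the claim.

The claim gives (2)$\Rightarrow$(1). Applying this implication to compact and to abelian subgroups gives (3)$\Rightarrow$(4).

Finally, assume (4). Let $K$ be a compact normal subgroup of a subgroup $H$, with $H/K$ abelian. Then $N(K)=1$, so $N(H)$ is abelian by Proposition 3.5. Hence $\mathcal C_H=\mathcal C_{N(H)}=\mathbb C$. By Lemma 2.2(1), every $M\rtimes_\omega H$ is a factor. The claim now gives (1). ∎

*Proof of Corollary C.* Let $H$ be a connected abelian normal subgroup of $V\rtimes L$. Suppose that $H\not\subset V$. Then $[H,V]$ is a nonzero invariant subspace, so $V\subset H$. This is impossible, since $H$ is abelian and $L$ acts faithfully. Hence $H$ is $0$ or $V$. The only invariant alternating bicharacter on $V$ is trivial, and Theorem B applies. ∎

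**Sharpness.** We end with the two examples announced in the introduction.

**Example 3.7.** *There is an action of $\mathbb R^2$ on a factor $M$ that is not strictly outer, although $M\rtimes H$ is a factor for every closed subgroup $H$.*

Take a free mixing probability measure preserving action of $\widehat{\mathbb R^2}$ on $X$. Let $\alpha^0$ be the dual action of $\mathbb R^2$ on the factor $M_0=L^\infty(X)\rtimes\widehat{\mathbb R^2}$. By Takesaki duality and freeness, the relative commutant $\mathcal C$ of $M_0$ in $M_0\rtimes\mathbb R^2$ is the center $L^\infty(X)$. The characters of $\mathbb R^2$ act on it by the original action.

If $H\neq\mathbb R^2$, then $H^\perp$ is noncompact and acts ergodically. So $\alpha^0|_H$ is strictly outer.

Let $\omega=e^{\mathrm i\Omega/2}$ with $\Omega$ symplectic, and let $z$ be central in $M_0\rtimes_\omega\mathbb R^2$. Argue as in (3.10) with the map $xu_s^\omega\mapsto xu_s\otimes\lambda_s^\omega$. The slices of the image of $z$ lie in $\mathcal C$ and satisfy (3.9). Since $\beta$ is trivial on $\mathcal C$, they are fixed by all characters, hence scalar. So $z$ commutes with $L^\infty(\mathbb R^2)$ and is scalar. Thus $M_0\rtimes_\omega H$ is a factor for every $H$.

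Now let $\alpha=\alpha^0\otimes\operatorname{Ad}\lambda^{\bar\omega}$ on $M=M_0\mathbin{\overline\otimes}\mathbb B(L^2\mathbb R^2)$. Then $M\rtimes H$ is an amplification of $M_0\rtimes_\omega H$, so it is a factor. On the other hand, $M\rtimes_{\bar\omega}\mathbb R^2$ is an amplification of $M_0\rtimes\mathbb R^2$, which is not a factor.

**Example 3.8.** *There is an action of a profinite group on the hyperfinite $\mathrm{II}_1$ factor that is not strictly outer, although its restriction to every closed abelian subgroup is.*

Put $G_0=1$. Choose a prime $p_n>n|G_{n-1}|$ and put
$$V_n=\big((\mathbb Z/p_n)^2\big)^{G_{n-1}},\qquad G_n=V_n\rtimes G_{n-1}.$$
The group $G_n$ acts on $M_n=M_{p_n}(\mathbb C)^{\otimes G_{n-1}}$. The subgroup $V_n$ acts by conjugation with the Weyl matrices $w_b$, $b\in(\mathbb Z/p_n)^2$, and $G_{n-1}$ permutes the tensor factors. So $G=\varprojlim G_n$ acts on $R=\overline\bigotimes_nM_n$. Each $V_n$ is ergodic on $M_n$ and trivial on the earlier factors, so this action is ergodic. It is therefore not minimal, and not strictly outer.

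Let $H<G$ be abelian, with image $H_n$ in $G_n$, and let $\chi\in\widehat H$. For large $n$, $\chi$ factors through $H_{n-1}$. By the Schur–Zassenhaus theorem, after a conjugation by $V_n$ we have $H_n=(H_n\cap V_n)\times H_{n-1}$. The functions in $H_n\cap V_n$ are then constant on $O=H_{n-1}$.

The space $(\mathbb C^{p_n})^{\otimes O}$ carries the permutation representation of $H_{n-1}$ and the commuting projective representation $b\mapsto w_b^{\otimes O}$. The cocycle of the latter is nondegenerate, since $p_n>|O|$. So the isotypic components of $H_{n-1}$ are all multiples of one irreducible projective representation. Nontrivial permutations have normalized trace at most $1/p_n$. The dimensions of these components therefore agree up to a factor $1+O(1/n)$.

Mapping the component of each character $\psi$ to that of $\psi\chi$, we obtain partial isometries $v_n\in M_n$ such that $\alpha_s(v_n)=\chi(s)v_n$ for $s\in H$ and $v_nv_n^*\to1$ strongly. They form a central sequence in $R$, and $v_n$ acts on $L^2(H,L^2R)$ as $\bar\chi\,(v_n\otimes1)$. For $c\in\mathcal C_H$, we obtain the weak limits
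$$c=\lim_nv_ncv_n^*=\bar\chi\cdot c.$$
As $\chi$ is arbitrary, $c$ is scalar.
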